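\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\DD}{{\mathcal{D}}}
\newcommand{\GG}{{\mathcal{G}}}
\newcommand{\HH}{{\mathcal{H}}}
\newcommand{\Su}{{\mathcal{S}}}
\newcommand{\XX}{{\mathcal{X}}}
\newcommand{\bu}{{\mathbf{u}}}
\newcommand{\bs}{{\mathbf{s}}}
\newcommand{\bn}{{\mathbf{n}}}
\newcommand{\bw}{{\mathbf{w}}}
\newcommand{\tr}{\operatorname{tr}}

\numberwithin{equation}{section}

\begin{document}

\title[Differentiability of the norm of almost Mathieu operators]
{Differentiability of the norm of almost Mathieu operators}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the norm of the almost Mathieu operator
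$H_{\theta,\lambda}=U+U^*+\frac{\lambda}{2}(V+V^*)$, where
$UV=e^{2\pi i\theta}VU$, as a function of $\theta$. For every
$\lambda\neq0$ we prove that the norm, and more generally every endpoint
of a spectral gap, is differentiable at every irrational $\theta$. As the
norm is known to have a corner at each rational, it is differentiable
exactly at the irrationals. For the Harper operator $(\lambda=2)$ and
almost every $\theta$, we also prove that the norm has a Taylor expansion
to all orders, and that the density of states has Hausdorff and packing
dimension zero.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

For real $\theta$, $\lambda$ and $\phi$, the almost Mathieu operator is
defined on $\ell^2(\Z)$ by
\begin{equation*}
\big(H(\theta,\lambda,\phi)\psi\big)_n=\psi_{n+1}+\psi_{n-1}
+\lambda\cos2\pi(n\theta+\phi)\,\psi_n .
\end{equation*}
All the phases $\phi$ are accounted for at once by the element
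$H_{\theta,\lambda}=U+U^*+\frac{\lambda}{2}(V+V^*)$ of the rotation
$C^*$-algebra $A_\theta$, generated by unitaries with
$UV=e^{2\pi i\theta}VU$. We write $\Sigma_{\theta,\lambda}$ for its
spectrum and $\tau$ for the canonical trace. The spectra of the Harper
operators $H_\theta=H_{\theta,2}$ form Hofstadter's butterfly. The
spectral measure $\nu_\theta$ of $H_\theta$ with respect to $\tau$ is
called the density of states.

The outline of the butterfly is the graph of
$\theta\mapsto\|H_\theta\|$. Explicit bounds for this function were found
by B\'eguin, Valette and \.Zuk \cite{BVZ}, and much sharper ones by Boca
and Zaharescu \cite{BZ}. Its minimum is of interest in dilation theory
\cite{GS}, and a conjecture on the location of that minimum was recently
disproved \cite{SL}.

Two general facts are known about the local shape of the graph. Improving
on H\"older estimates such as those of \cite{AMS}, Bellissard \cite{Be2}
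proved that the norm and the endpoints of open gaps are locally Lipschitz
in $\theta$. At a rational point one has the Rammal--Wilkinson formula
(see \cite{Be1}, \cite{RB}, \cite{HS}): if $\lambda\neq0$, there are
$b\in\R$ and $c>0$, depending on $p/q$ and $\lambda$, such that
\begin{equation}\label{I1}
\|H_{p/q+\delta,\lambda}\|=\|H_{p/q,\lambda}\|+b\delta-c|\delta|
+o(\delta)\qquad \delta\to0 .
\end{equation}
Thus the norm has a dense set of corners and is differentiable almost
everywhere. To our knowledge, no specific $\theta$ was known at which
$\|H_\theta\|$ is differentiable.

Our main result settles the question at all the remaining points. Let
$\lambda\neq0$, let $\theta$ be \emph{any} irrational number, and let
$E(\theta)$ be an endpoint of a component of
$\R\setminus\Sigma_{\theta,\lambda}$. Continue this endpoint to nearby
$\theta'$. We prove in Section 3 (Theorem \ref{T3.4}) that the limit
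\begin{equation}\label{I2}
E'(\theta)=\lim_{\substack{\theta',\theta''\to\theta\\ \theta'\neq\theta''}}
\frac{E(\theta')-E(\theta'')}{\theta'-\theta''}
\end{equation}
exists. Together with \eqref{I1}, this gives for every $\lambda\neq0$
\begin{equation}\label{I3}
\theta'\mapsto\|H_{\theta',\lambda}\|\ \text{ is differentiable at }\theta
\quad\Longleftrightarrow\quad \theta\ \text{ is irrational.}
\end{equation}
The one-sided derivatives of the norm therefore exist everywhere, and they
are continuous at every irrational. Each local minimum of the norm is an
irrational zero of its derivative. Statement \eqref{I3} is a quantum
counterpart of Mather's theorem on the minimal action of twist maps
\cite{Ma}.

The proof also identifies the derivative. If $E(\theta)$ had a rapidly
decaying unit eigenvector $\psi$, one would expect
$E'(\theta)=\sum_n n\,v'(n\theta+\phi)\psi_n^2$, where
$v(x)=\lambda\cos2\pi x$. But the Harper operator has no eigenvectors. For
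$\lambda\geq2$ we replace the weights $\psi_n^2$ by a canonical singular
probability measure $\mu$ on $\T=\R/\Z$, and show that
\begin{equation}\label{I4}
E'(\theta)=\eta(\T),
\end{equation}
where $\eta$ is the only singular signed measure on $\T$ such that
\begin{equation}\label{I5}
\int\big(f(x)-f(x-\theta)\big)\,d\eta(x)=\int fv'\,d\mu
\qquad f\in C(\T).
\end{equation}

The last two sections deal with the Harper operator. We prove (Theorem
\ref{T5.3}) that for almost every $\theta$ there are numbers
$b_0,b_1,\dots$ with
\begin{equation}\label{I6}
\|H_{\theta+\delta}\|=b_0+b_1\delta+\dots+b_n\delta^n+O(|\delta|^{n+1})
\qquad\text{for every } n,
\end{equation}
although the corners \eqref{I1} accumulate at $\theta$. The reason is that
the density of states is extremely concentrated near the edge of the
spectrum. The same happens near $\nu_\theta$-almost every energy, and we
prove (Theorem \ref{T5.2}) that
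\begin{equation}\label{I7}
\dim_H\nu_\theta=\dim_P\nu_\theta=0\qquad\text{for almost every }\theta .
\end{equation}
Here $\dim_H$ and $\dim_P$ are the Hausdorff and the packing dimension.
For comparison, the spectrum of $H_\theta$ has Hausdorff dimension at most
$1/2$ for all irrational $\theta$ \cite{BJK}, and zero when $\theta$ is
exponentially well approximable \cite{ALSZ}. Qu and Wang \cite{QW} proved
that this dimension exceeds a positive constant for almost every $\theta$.
They expected $\dim_H\nu_\theta$ to be almost everywhere equal to a
positive constant, which \eqref{I7} disproves.

Several of our tools come from earlier work. The difference equations of
Section 2, their one-sided solutions, and their use to bound the number of
eigenstates go back to Riedel (see \cite{Ri}). Section 4 uses the comb
maps of Marchenko and Ostrovskii \cite{MO} and the factorization method
for Lax equations \cite{RS}. The cocycles considered there are relatives
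of the monodromy matrices of Buslaev and Fedotov \cite{BuF} and of the
unitary almost Mathieu operator. Following the heights of gaps along a
parameter is the method of Borgnia, Faust and Li \cite{BF}, \cite{BFL}.
Our lower bound for these heights recovers the theorem of \cite{BF} that
all the gaps of $H_\theta$ are open.

We do not know whether the derivative of $\|H_\theta\|$ has bounded
variation, or whether \eqref{I6} fails at the golden mean.

\section{Uniqueness of the symmetric eigenstates of $H_{\theta,\lambda}$}

In this section $\theta$ is irrational, $\lambda\geq2$,
$\gamma=\lambda/2$ and $H=H_{\theta,\lambda}$. We shall use the following
theorem, due to Delyon \cite{De} for $|\lambda'|<2$ and to Jitomirskaya
\cite{Ji} for $|\lambda'|=2$:
\begin{equation}\label{2.1}
\text{if $|\lambda'|\leq2$, then $H(\theta,\lambda',\phi)$ has no
eigenvalues, for any $\phi$.}
\end{equation}

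Put $W_{m,n}=e^{-\pi imn\theta}U^mV^n$. To a linear functional $\omega$ on
the span of these elements we attach the array $c_{m,n}=\omega(W_{m,n})$.
We call $\omega$ \emph{symmetric} if $c_{m,n}=c_{|m|,|n|}$ and, in the case
$\lambda=2$, also $c_{m,n}=c_{n,m}$. The three linear maps that send
$W_{m,n}$ to $W_{-m,n}$, to $W_{m,-n}$ and to $W_{n,m}$ are
antiautomorphisms preserving $\tau$. The first two fix $H$, and so does
the third when $\lambda=2$. Hence the functionals $a\mapsto\tau(f(H)a)$
are symmetric. This remark applies to rational $\theta$ as well.

Suppose that $\omega$ is symmetric and that, for some $E\in\R$,
\begin{equation}\label{2.2}
\omega\big((H-E)a\big)=\omega\big(a(H-E)\big)=0\qquad\text{for all }a.
\end{equation}
Let $C_m=\cos\pi m\theta$ and $S_m=\sin\pi m\theta$. Adding and
subtracting the two relations for $a=W_{m,n}$, we get
\begin{equation}\label{2.3}
\begin{split}
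C_n(c_{m+1,n}+c_{m-1,n})+\gamma C_m(c_{m,n+1}+c_{m,n-1})&=Ec_{m,n},\\
S_n(c_{m+1,n}-c_{m-1,n})-\gamma S_m(c_{m,n+1}-c_{m,n-1})&=0 .
\end{split}
\end{equation}
Set $x_m=c_{m,0}$ and $y_m=S_mc_{m,1}$. We take $n=0$ in the first
equation. We then take $n=1$ in both and eliminate $c_{m,2}$. This yields,
for $m\geq1$,
\begin{equation}\label{2.4}
\begin{split}
x_{m+1}+x_{m-1}-Ex_m&=-2\gamma\,(C_m/S_m)\,y_m,\\
y_{m+1}+y_{m-1}-Ey_m&=-2\gamma\,C_mS_m\,x_m .
\end{split}
\end{equation}
We also have $y_0=0$ and
\begin{equation}\label{2.5}
2c_{1,0}+2\gamma c_{0,1}=Ec_{0,0}.
\end{equation}
So $c_{0,0}$, $c_{1,0}$ and $c_{1,1}$ determine the rows $n=0,1$. By
\eqref{2.3} they determine the whole array.

\begin{prop}\label{P2.1}
For every $E\in\R$, at most one symmetric state on $A_\theta$ satisfies
\eqref{2.2}.
\end{prop}

{\sl Proof.}
Let $\omega$ be such a state and let $\Omega$ be its cyclic vector in the
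GNS representation, so that $H\Omega=E\Omega$. Suppose that
$U\chi=e^{2\pi i\phi}\chi$ for a unit vector $\chi$. The vectors $V^n\chi$
are orthonormal, and the sequence $\psi_n=\langle\Omega,V^n\chi\rangle$ in
$\ell^2(\Z)$ satisfies $\gamma H(\theta,4/\lambda,\phi)\psi=E\psi$. By
\eqref{2.1} it is zero. Hence $\Omega$ lies in the continuous subspace of
$U$. Wiener's lemma shows that, for fixed $n$, the numbers $|c_{m,n}|$
tend to zero in Ces\`aro mean as $m\to\infty$.

Let $\tilde\omega$ be a second such state. By \eqref{2.4} the expression
\begin{equation*}
x_{m+1}\tilde y_m-x_m\tilde y_{m+1}+y_{m+1}\tilde x_m-y_m\tilde x_{m+1}
\end{equation*}
does not depend on $m\geq0$. Its Ces\`aro limit is zero, and its value at
$m=0$ is $y_1-\tilde y_1$. Thus $c_{1,1}=\tilde c_{1,1}$. When
$\lambda=2$, \eqref{2.5} gives $c_{1,0}=\tilde c_{1,0}=E/4$, and we are
done.

Let $\lambda>2$. The element
\begin{equation*}
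H-E=U^*\big(1+U(\gamma V+\gamma V^*-E)+U^2\big)
\end{equation*}
has a two-sided inverse $T_U$ among the formal series in increasing powers
of $U$. This series involves only the $W_{m,n}$ with $|n|<m$. Its
coefficient at $W_{1,0}$ is $1$, and its coefficient at $W_{m,m-1}$ has
modulus $\gamma^{m-1}$. Define $T_{U^*}$, $T_V$ and $T_{V^*}$ in the same
way; the four series have disjoint supports. The formal sum
$T_U+T_{U^*}-T_V-T_{V^*}$ is annihilated by $H-E$ on both sides. Its
coefficients therefore form a symmetric solution $(t_{m,n})$ of
\eqref{2.3}. This solution is unbounded, and $t_{0,0}=t_{1,1}=0$,
$t_{1,0}=1$. It follows that
$c_{m,n}-\tilde c_{m,n}=(c_{1,0}-\tilde c_{1,0})\,t_{m,n}$. The left-hand
side is bounded, so it vanishes.
\qed

\section{A proof of the differentiability of the spectral edges at
irrational $\theta$}

We have $\Sigma_{\theta,\lambda}=\Sigma_{\theta,-\lambda}
=-\Sigma_{\theta,\lambda}$ and, by Aubry--Andr\'e duality,
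$\Sigma_{\theta,\lambda}=\frac{\lambda}{2}\Sigma_{\theta,4/\lambda}$. It
is thus enough to consider $\lambda\geq2$ and left endpoints of gaps. We
fix an irrational $\theta$ and a point $z_0>\min\Sigma_{\theta,\lambda}$
outside $\Sigma_{\theta,\lambda}$, and set
\begin{equation*}
\begin{split}
E(\theta')&=\max\big(\Sigma_{\theta',\lambda}\cap(-\infty,z_0)\big),\\
\DD&=\{(\theta',z)\,;\,|\theta'-\theta|<\delta_0,\ E(\theta')<z\leq z_0\},
\end{split}
\end{equation*}
with $\delta_0$ small. The function $E$ is continuous \cite{AMS}, and it
is the norm when $z_0$ is large. All constants in this section are uniform
on $\DD$.

We use some standard facts (see \cite{DF}) about the transfer matrix
\begin{equation*}
A(x)=A_z(x)=\begin{pmatrix}z-v(x)&-1\\1&0\end{pmatrix},\qquad
v(x)=\lambda\cos2\pi x .
\end{equation*}
For $(\theta',z)\in\DD$, it defines a uniformly hyperbolic cocycle over
$x\mapsto x+\theta'$. The unstable and the stable direction have arguments
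$\alpha_+<\alpha_-<\alpha_++\pi$, which are smooth in $(x,\theta',z)$. As
$z$ decreases, $\alpha_+$ increases and $\alpha_-$ decreases. The Lyapunov
exponent, averaged over $x$, is
\begin{equation*}
L(\theta',z)=\tau\big(\log|z-H_{\theta',\lambda}|\big)\geq
L_0=\log(\lambda/2).
\end{equation*}
It is smooth on $\DD$ and concave in $z$. For irrational $\theta'$ it is
continuous in $z\in\C$ and equals $L_0$ on the spectrum \cite{BJ}.

The function $L(\theta,\cdot)-L_0$ is positive and harmonic off the
spectrum. Harnack's inequality in a slit disc gives
$L(\theta,z)-L_0\geq c\sqrt{z-E(\theta)}$ for $z$ just above $E(\theta)$,
so $\partial_zL(\theta,z)\to\infty$ as $z\downarrow E(\theta)$. By
concavity and the continuity of $\partial_zL$ on $\DD$,
\begin{equation}\label{3.1}
I:=\partial_zL(\theta',z)\longrightarrow\infty\qquad\text{as }
(\theta',z)\to(\theta,E(\theta))\text{ in }\DD .
\end{equation}
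We shall show that the slope $-\partial_{\theta'}L/\partial_zL$ of the
level curves of $L$ has a limit at this point.

\begin{lem}\label{L3.1}
If $\delta_0$ is small, there is a smooth map $\bn:\R\to\R^2$, with
$\bn(x+1)=\pm\bn(x)$, such that the following hold uniformly on
$\R\times\DD$.

{\em (i)} The argument of $\bn(x)$ lies in $(\alpha_-,\alpha_++\pi)$ and
stays away from both ends.

{\em (ii)} The number $c(x)=\det\big(\bn(x+\theta'),A(x)\bn(x)\big)$ stays
away from zero.
\end{lem}

{\sl Proof.}
Take first $\theta'=\theta$. Let $F_{x,z}$ be the lift to $\R$ of the
action of $A_z(x)$ on directions that maps $\alpha_\pm(x,z)$ to
$\alpha_\pm(x+\theta,z)$. It is a nonincreasing function of $z$. At
$z=z_0$, choose smooth vectors $\bu_0$, $\bs_0$ with arguments $\alpha_+$,
$\alpha_-$, normalized so that the multiplier of $\bu_0$ is everywhere
larger in modulus than that of $\bs_0$. Put $\bn=\bs_0-\bu_0$. Its argument
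$\beta(x)$ lies in $(\alpha_-(x,z_0),\alpha_+(x,z_0)+\pi)$, and
$F_{x,z_0}(\beta(x))>\beta(x+\theta)$.

Assertion (i) holds at $(\theta',z_0)$ by continuity, and then on $\DD$ by
the monotonicity of $\alpha_\pm$. For $\theta'=\theta$ and
$E(\theta)<z\leq z_0$ we have
\begin{equation*}
\begin{split}
\beta(x+\theta)<F_{x,z_0}(\beta(x))&\leq F_{x,z}(\beta(x))
\leq\alpha_+(x+\theta,z)+\pi\\
&\leq\alpha_-(x+\theta,z_0)+\pi<\beta(x+\theta)+\pi .
\end{split}
\end{equation*}
Hence $c(x)\neq0$ for $\theta'=\theta$ and all $z\in[E(\theta),z_0]$. Now
(ii) follows by compactness.
\qed

\medskip

We normalize the unstable and stable vectors by
$\det(\bu,\bn)=\det(\bs,\bn)=1$, and define $\rho$ and $\Lambda_\pm$ by
\begin{equation*}
\rho=\frac1{\det(\bu,\bs)},\qquad
A\bu=\Lambda_+\bu(\cdot+\theta'),\qquad
A\bs=\Lambda_-\bs(\cdot+\theta').
\end{equation*}
By Lemma \ref{L3.1}, the quantities $|\bu|$, $|\bs|$, $|\Lambda_\pm|$ are
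bounded above and away from zero, and $\rho$ is bounded below by a
positive constant. The function $\kappa=c/\Lambda_+$ has constant sign,
and is also bounded above and away from zero in modulus. Since
$\bs=\bu+\bn/\rho$, we have $\Lambda_-=\Lambda_+-c/\rho$, and so
\begin{equation}\label{3.2}
\rho(x+\theta')=\Lambda_+\Lambda_-\rho=\Lambda_+^2(\rho-\kappa).
\end{equation}

The diagonal entry of $(z-H(\theta',\lambda,x))^{-1}$ at the origin is
$G=\rho\,u_1s_1$. It is the upper left entry of the matrix
\begin{equation}\label{3.3}
P=\tfrac12\rho\,(\bu\bs^T+\bs\bu^T)=\rho\,\bu\bu^T+O(1),\qquad
P(x+\theta')=A(x)P(x)A(x)^T .
\end{equation}
We also set $j=\rho\det(\bu',\bs)$, where a prime on a function means
$\partial_x$. We differentiate $A\bu=\Lambda_+\bu(\cdot+\theta')$ with
respect to one of the variables $x$, $z$, $\theta'$, take the determinant
with $A\bs$, and multiply by $\rho$. With
$g=\rho\det(\partial\bu,\bs)$, the result is
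\begin{equation*}
\partial(z-v)\,G+g-g(\cdot+\theta')
=\partial\log|\Lambda_+|+(\partial\theta')\,j(\cdot+\theta').
\end{equation*}
Since $L=\int_\T\log|\Lambda_+|$, the three cases give
\begin{equation}\label{3.4}
I=\int_\T G,\qquad \partial_{\theta'}L=-\int_\T j,\qquad
j-j(\cdot+\theta')=v'G+(\log|\Lambda_+|)' .
\end{equation}
By \eqref{3.3} we have $\tr P=G+G(\cdot-\theta')$, and therefore
\begin{equation}\label{3.5}
2I=\int_\T\rho\,|\bu|^2+O(1).
\end{equation}

\begin{lem}\label{L3.2}
On $\DD$ we have $\displaystyle\int_\T j^2/\rho\leq C\int_\T\rho$.
\end{lem}

{\sl Proof.}
Fix a smooth vector $\mathbf e(x)$ with $\det(\mathbf e,\bn)=1$ and the
same periodicity as $\bn$. Write $\bu=\mathbf e+m\bn$. The function $m$ is
periodic and bounded, and $|j|\leq C\rho\,(1+|m'|)$. Invariance of $\bu$
reads $m(x+\theta')=f(x,m(x))$. Here $f(x,\cdot)$ is a M\"obius map of
determinant one, whose coefficients have bounded derivatives in $x$. Its
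denominator is $\Lambda_+=\det(A\mathbf e,\bn(\cdot+\theta'))-cm$.
Differentiating twice, we find
\begin{equation*}
m''(x+\theta')=\Lambda_+^{-2}\big(m''+2\kappa\,m'^2\big)+O(1+|m'|).
\end{equation*}
We multiply by \eqref{3.2} and integrate over $\T$. The terms
$\int\rho\,m''$ cancel, and what remains is
\begin{equation*}
-\int\kappa\,m''+2\int(\rho-\kappa)\kappa\,m'^2
=O\Big(\int\rho\,(1+|m'|)\Big).
\end{equation*}
As $\kappa'=\kappa^2m'+O(1)$, an integration by parts turns this into
\begin{equation*}
\int\kappa\,(2\rho-\kappa)\,m'^2=O\Big(\int\rho\,(1+|m'|)\Big).
\end{equation*}
By \eqref{3.2} we have $2\rho-\kappa\geq\rho$. Thus
$\int\rho\,m'^2\leq C\int\rho\,(1+|m'|)$, and the Cauchy--Schwarz
inequality gives $\int\rho\,m'^2\leq C\int\rho$.
\qed

\medskip

By \eqref{3.1}, \eqref{3.3} and \eqref{3.5}, the matrix-valued measures
$I^{-1}P\,dx$ stay bounded as $(\theta',z)\to(\theta,E(\theta))$.

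\begin{lem}\label{L3.3}
Every weak-$*$ limit $P_\infty$ of these measures is positive semidefinite
and singular with respect to Lebesgue measure.
\end{lem}

{\sl Proof.}
Positivity follows from \eqref{3.1} and \eqref{3.3}. Let now
$A=A_{E(\theta)}$. The density $p$ of the absolutely continuous part of
$P_\infty$ is integrable and satisfies $p(x+\theta)=A(x)p(x)A(x)^T$. By
ergodicity its rank is almost everywhere constant. Suppose that this rank
is not zero.

Keep $\theta'=\theta$ and let $z\downarrow E(\theta)$. By monotonicity
$\bu$ converges pointwise to a nonzero vector $\bu_\infty$. It satisfies
$A\bu_\infty=\Lambda\,\bu_\infty(\cdot+\theta)$, where $\Lambda$ has a
constant sign $\varepsilon$. If $p$ has rank two, let $\bw$ be the
positive multiple of $\bu_\infty$ with $\bw^Tp^{-1}\bw=1$. If $p$ has rank
one, write $p=\bw\bw^T$. By ergodicity $\bw$ is then parallel to
$\bu_\infty$ either almost everywhere or almost nowhere. We fix its sign
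by $\bw^T\bu_\infty>0$ in the first case, and by
$\det(\bw,\bu_\infty)>0$ in the second.

In all cases $|\bw|^2\leq\tr p$, the map $\bw$ is periodic or
antiperiodic, and $A\bw=\varepsilon\bw(\cdot+\theta)$. Its first component
$\psi$ is a nonzero square integrable solution of
\begin{equation*}
\varepsilon\big(\psi(x+\theta)+\psi(x-\theta)\big)+v(x)\psi(x)
=E(\theta)\psi(x).
\end{equation*}
The Fourier coefficients of $\psi$ form an eigenvector of
$H(\theta,4/\lambda,\phi)$ for some $\phi$. This contradicts \eqref{2.1}.
\qed

\begin{thm}\label{T3.4}
For every $\lambda\neq0$, every irrational $\theta$ and every endpoint
$E(\theta)$ of a component of $\R\setminus\Sigma_{\theta,\lambda}$, the
limit \eqref{I2} exists. For $\lambda\geq2$ it is given by \eqref{I4} and
\eqref{I5}, where $\mu$ is the spectral measure of $V=e^{2\pi ix}$ in the
unique symmetric state that satisfies \eqref{2.2} with $E=E(\theta)$.
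\end{thm}

{\sl Proof.}
We keep the reductions made above. All limits are taken as
$(\theta',z)\to(\theta,E(\theta))$ in $\DD$.

The resolvent $R=(z-H_{\theta',\lambda})^{-1}$ satisfies $R\geq-C$, and
$\tau(R)=I\to\infty$. Hence the arrays $\tau(RW_{m,n})/I$ are bounded, and
each of their limit points is the array of a symmetric state on
$A_\theta$ satisfying \eqref{2.2}. By Proposition \ref{P2.1} there is only
one limit point. Since $\tau(RV^n)=\int_\T Ge^{2\pi inx}dx$, we infer that
$I^{-1}G\,dx\to\mu$.

By Lemma \ref{L3.2} and \eqref{3.5}, we have for real $f\in C(\T)$ and
large $I$
\begin{equation*}
\Big|\frac1I\int fj\,\Big|^2\leq\frac CI\int f^2\rho .
\end{equation*}
So the measures $I^{-1}j\,dx$ are bounded. Let $\eta$ be a limit point.
Passing to a subsequence, we may assume that $I^{-1}P\,dx\to P_\infty$.
Then $|\int f\,d\eta|^2\leq C\int f^2\,d(\tr P_\infty)$, so $\eta$ is
absolutely continuous with respect to $\tr P_\infty$. By Lemma \ref{L3.3}
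it is singular.

We test the last relation in \eqref{3.4} against a smooth function and
divide by $I$. The term containing the bounded function
$\log|\Lambda_+|$ disappears in the limit, and we obtain \eqref{I5}. Two
solutions of \eqref{I5} differ by a measure invariant under an irrational
rotation, that is, by a multiple of Lebesgue measure. Only one solution
can therefore be singular. Consequently $I^{-1}j\,dx\to\eta$, and
\begin{equation}\label{3.6}
-\frac{\partial_{\theta'}L}{\partial_zL}=\frac1I\int_\T j
\longrightarrow b:=\eta(\T).
\end{equation}

Given $\delta>0$, choose $z_1>E(\theta)$, an open interval $\mathcal I$
around $\theta$ and $t_0>0$ with the following properties. For
$\theta'\in\mathcal I$ we have $E(\theta')<z_1$ and
$L(\theta',z_1)>L_0+t_0$. If also $E(\theta')<z\leq z_1$, then
$\partial_zL>0$ and the quotient in \eqref{3.6} is within $\delta$ of $b$.
For $0<t<t_0$ set
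\begin{equation*}
z_t(\theta')=\inf\{z\in(E(\theta'),z_1]\,;\,L(\theta',z)>L_0+t\}.
\end{equation*}
Near a point where $z_t>E$, the function $z_t$ is smooth and
$|z_t'-b|\leq\delta$. Every irrational $\theta'$ is such a point, because
$L(\theta',E(\theta'))=L_0$. At a point where $z_t=E$, the function $z_t$
is still continuous, since it is upper semicontinuous and bounded below by
the continuous function $E$. The mean value inequality allows a countable
exceptional set, so
\begin{equation*}
|z_t(\theta')-z_t(\theta'')-b(\theta'-\theta'')|
\leq\delta\,|\theta'-\theta''|\qquad\theta',\theta''\in\mathcal I .
\end{equation*}
Finally $z_t\to E$ pointwise as $t\to0$, because $L\geq L_0$ and $L$ is
strictly increasing in $z$. The same inequality therefore holds for $E$.
\qed

\section{Estimates for the Lyapunov exponent in the gaps of a Harper
operator}

From now on $\lambda=2$ and $\theta$ is irrational, with partial quotients
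$a_n$ and convergents $p_n/q_n$. We write $\|x\|_\T$ for the distance from
$x$ to $\Z$. By gap labelling, on each bounded gap one has
$\nu_\theta((E,\infty))\equiv k\theta\pmod1$ for some $k\neq0$. Let $h_k$
be the maximum of $L$ on the gap with label $k$, and put $h_k=0$ if there
is no such gap. Then $h_{-k}=h_k$. Also $h_k\to0$, because $L$ is
continuous and vanishes on the spectrum. The function
\begin{equation}\label{4.1}
w(z)=\int\log(z-E)\,d\nu_\theta(E)=t+i\pi s
\end{equation}
maps the upper half-plane conformally onto a comb, namely the half-strip
$t>0$, $0<s<1$, with the slits $0<t\leq h_k$, $s\equiv k\theta$ removed
(cf.\ \cite{MO}).

To estimate $h_k$, we place the transfer matrices in a two-parameter
family. Let
\begin{equation*}
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
X=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad R_\varphi=e^{\varphi J},
\end{equation*}
so that $XR_\varphi=R_{-\varphi}X$. For $\epsilon\neq0$ and
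$c=\sqrt{1+\epsilon^2}$, define matrices in $SL_2(\R)$ by
\begin{equation*}
B=\epsilon^{-1}(cR_\varphi+X),\qquad N(x)=c+\epsilon R_{2\pi x}X,\qquad
M=M_{\epsilon,\varphi}=BN .
\end{equation*}
We have $\tr M=\Delta+2\cos2\pi x$, where $(\epsilon,\varphi,\Delta)$ lies
on the smooth surface
\begin{equation*}
\Su_0=\{(\epsilon,\varphi,\Delta)\in\R\times(\R/2\pi\Z)\times\R\,;\,
\epsilon\Delta=2(1+\epsilon^2)\cos\varphi\}.
\end{equation*}
Direct multiplication gives
\begin{equation}\label{4.2}
M_{\epsilon,\varphi+\pi}(x)=-JM_{\epsilon,\varphi}(x+\tfrac12)J^{-1},\qquad
M_{-\epsilon,\varphi}(x)=-M_{\epsilon,\varphi}(x+\tfrac12),
\end{equation}
\begin{equation}\label{4.3}
M_{1/\epsilon,\pi\theta-\varphi}(x-\tfrac\theta2)
=K(x+\theta)M_{\epsilon,\varphi}(x)K(x)^{-1}.
\end{equation}
Here $K(x)=R_{\pi x-(\pi\theta+\varphi)/2}XB^{-1}$ for $\epsilon>0$, and
$K$ is $J$ times this matrix for $\epsilon<0$.

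The locus $\epsilon=0$ of $\Su_0$ consists of the two lines
$\varphi=\pm\pi/2$. Near them $(\epsilon,\Delta)$ are coordinates, and
$d\epsilon\wedge d\varphi/\epsilon$ extends to a smooth area form.
Conjugation by $\operatorname{diag}(1,\epsilon/2)$ turns $M$ into
\begin{equation*}
\begin{pmatrix}\alpha&(\alpha^2-1)/\beta\\ \beta&\alpha\end{pmatrix}
\begin{pmatrix}c-\epsilon\sin2\pi x&2\cos2\pi x\\
\frac12\epsilon^2\cos2\pi x&c+\epsilon\sin2\pi x\end{pmatrix},
\end{equation*}
where $\alpha=\Delta/2c$ and $\beta=(1+c\sin\varphi)/2$. This family is
smooth across the line $\varphi=\pi/2$. On that line it is conjugate, by a
constant in $SL_2(\R)$, to the Harper cocycle $A_\Delta(x+\frac12)$. The
other line is treated by \eqref{4.2}.

We glue two copies of $\Su_0$ along $\epsilon\neq0$ by the area preserving
map $(\epsilon,\varphi)\mapsto(1/\epsilon,\pi\theta-\varphi)$, and use the
cocycle $M(x-\theta/2)$ on the second copy. The resulting surface $\Su$ is
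the union of the two pieces $|\epsilon|\leq1$. It is covered by charts,
each carrying a smooth family of cocycles over $x\mapsto x+\theta$. On
overlaps these cocycles are conjugate by real, entire, $2$-periodic
matrices.

The Lyapunov exponent $L$ is a continuous function on $\Su$ \cite{AJS}. By
\cite{Av}, the exponent of $M(\cdot+iy)$ is a convex, piecewise affine
function of $y$ with slopes in $2\pi\Z$. If this function is positive and
affine near $0$, then $M$ is uniformly hyperbolic. The coefficients of
$e^{\pm2\pi ix}$ in $M$ have trace $1$ and determinant $0$, so the
exponent is $2\pi|y|+o(1)$ as $|y|\to\infty$. It follows that
\begin{equation}\label{4.4}
L\big(M(\cdot+iy)\big)=\max(L,2\pi|y|).
\end{equation}

In particular $M$ is uniformly hyperbolic wherever $L>0$. At such a point
let $\sigma(x)$ be the involution equal to $1$ on the unstable line and to
$-1$ on the stable line. We note two of its properties.

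(a) A continuous $2$-periodic solution of $g(x+\theta)M(x)=M(x)g(x)$ is a
linear combination of $1$ and $\sigma$ with constant coefficients. Indeed,
hyperbolicity forces $g$ to be diagonal in the splitting, and the diagonal
entries are invariant under the rotation.

(b) The function $\sigma$ has no holomorphic extension to $\Im x>0$.
Otherwise $M$ would have a holomorphic invariant splitting there. Its
exponent would then be the modulus of an affine function of $y>0$,
contrary to \eqref{4.4}.

Set $\ell=-\log|\epsilon|$. The Hamiltonian vector field
$\XX=2(\partial_\ell L\,\partial_\varphi-\partial_\varphi L\,\partial_\ell)$
is smooth on $\{L>0\}\subset\Su$. Let $\HH$ be the Hilbert transform,
$\HH e^{2\pi inx}=-i\operatorname{sgn}(n)e^{2\pi inx}$.

\begin{lem}\label{L4.1}
In each chart we have $\XX M=Y(x+\theta)M(x)-M(x)Y(x)$, where
$Y=\HH\sigma+C$ and $C$ is a real traceless matrix that does not depend on
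$x$ and depends smoothly on the point.
\end{lem}

{\sl Proof.}
Let first $\epsilon>0$. With $\sinh u=e^\ell$ and $\sinh r=e^{-\ell}$,
\begin{equation*}
B=R_{\varphi/2}\,e^{uX}R_{\varphi/2},\qquad
N=R_{\pi x}\,e^{rX}R_{-\pi x}.
\end{equation*}
We transport $\sigma$ through these factors by conjugation, and at each
position we write its mean as $\langle\sigma\rangle=aJ+bX+dJX$. Inserting
an infinitesimal factor $1+Z$, with $Z$ traceless, changes $L$ by
$\frac12\int\tr(\sigma Z)$. Rotations do not change $a$, so $a$ takes at
most two values. These agree, since $L$ is unchanged when $x$ is
translated. The coefficient $b$ has the same value $b_u$ on both sides of
$e^{uX}$, and the same value $b_r$ on both sides of $e^{rX}$. Hence
\begin{equation*}
\partial_\varphi L=-a,\qquad \partial_\ell L=b_u\tanh u-b_r\tanh r .
\end{equation*}

Put $\HH_\pm\sigma=\HH\sigma\pm\frac12[J,\langle\sigma\rangle]$. These
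operators commute with translations and with conjugation by constant
rotations. Testing on the functions $R_{2\pi nx+\alpha}X$ and $f(x)J$, we
find
\begin{equation*}
R_{-\pi x}(\HH_+\sigma)R_{\pi x}=\HH_-(R_{-\pi x}\sigma R_{\pi x}).
\end{equation*}
Let $F=e^{uX}$, and let $\sigma_1$ and $\sigma_2=F\sigma_1F^{-1}$ be the
values on the two sides of $F$. Their means have the same coefficient $a$,
which forces $d_1=-d_2=a\tanh u$. As $\HH$ commutes with conjugation by
$F$, we get
\begin{equation*}
(\HH_\pm\sigma_2)F-F\,\HH_\pm\sigma_1
=\pm\tanh u\,\big(b_u(JF+FJ)+2aXF\big).
\end{equation*}
The same holds for $e^{rX}$. We use the upper sign for $e^{uX}$ and the
lower sign for $e^{rX}$, and obtain
\begin{equation*}
\begin{split}
&(\HH_+\sigma)(x+\theta)M-M\,\HH_+\sigma\\
&\quad=2\tanh u\,(b_u\partial_\varphi B+a\,\partial_uB)N
-\tanh r\,B\big(b_r(JN+NJ)+2a\,\partial_rN\big)\\
&\quad=\XX M+b_r\tanh r\,[J,M].
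\end{split}
\end{equation*}
The last step uses $B(JN+NJ)=2\partial_\varphi M-[J,M]$. This proves the
lemma for $\epsilon>0$, and by \eqref{4.2} for $\epsilon<0$.

A conjugation independent of $x$ only changes $C$. In a chart around a
line $\epsilon=0$, the equation shows that $[C,M]$ extends smoothly across
the line. Only scalar constants commute with the Harper cocycle, so the
map $C\mapsto[C,M]$ is injective there on traceless matrices. Hence $C$
extends smoothly too.
\qed

\begin{prop}\label{P4.2}
The function $L$ has no critical points in $\{L>0\}\subset\Su$. For every
$t\geq0$ we have
\begin{equation}\label{4.5}
\int_0^\infty\big|\{\varphi\in[0,\pi)\,;\,L(\epsilon,\varphi)\leq t\}\big|
\,\frac{d\epsilon}{\epsilon}=2\pi t .
\end{equation}
\end{prop}

{\sl Proof.}
At a critical point, Lemma \ref{L4.1} and (a) show that $\HH\sigma+C$ is a
real multiple of $\sigma$. All the nonzero Fourier modes of $\sigma$ must
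then vanish, contrary to (b).

Let $0<|\epsilon|\leq1$ and let $|\Delta|$ be large. The matrix $B$ has
trace $\Delta/c$, and its spectral projections have norm
$O(1/|\epsilon\Delta|)$. In a basis of unit eigenvectors of $B$ we thus
have $N=c+O(1/|\Delta|)$. So $M$ preserves a constant cone, and
\begin{equation}\label{4.6}
L=\log|\Delta|+O(1/|\Delta|)\qquad|\epsilon|\leq1 .
\end{equation}
Hence $L$ is proper on $\Su$, and each level set $\{L=t\}$ with $t>0$ is a
finite union of closed orbits of $\XX$.

Follow such an orbit, of period $T$, with time variable $s$, and solve
$\dot g=Yg$, $g_0=1$. By Lemma \ref{L4.1} we have
$M_s=g_s(\cdot+\theta)M_0g_s^{-1}$, whence
$\sigma_s=g_s\sigma_0g_s^{-1}$. The matrix $g_se^{-is\sigma_0}$ solves the
same differential equation with $Y-i\sigma_s$ in place of $Y$. The latter
has no negative Fourier modes, so $g_se^{-is\sigma_0}$ extends
holomorphically to $\Im x>0$. At a change of chart we multiply $g_s$ by
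the transition matrix, which preserves these properties. After one turn,
(a) gives $g_T=\alpha+\beta\sigma_0$ with $\alpha$ and $\beta$ real. By
(b), the matrix $g_Te^{-iT\sigma_0}$ is scalar. Thus $e^{2iT}$ is real,
and $T\in\frac\pi2\Z$.

The derivative in $t$ of the area of $\{L\leq t\}$ is twice the sum of the
periods on $\{L=t\}$. It is continuous and takes values in $\pi\Z$, so the
area is an affine function of $t>0$. On the other hand
$|\Delta|=4\cosh\ell\,|\cos\varphi|$. By \eqref{4.6}, as $t\to\infty$ the
area equals
\begin{equation*}
4\int_0^{2\pi}\big(t-\log|2\cos\varphi|\big)\,d\varphi+o(1)=8\pi t+o(1).
\end{equation*}
So it is exactly $8\pi t$. The symmetries \eqref{4.2} now give
\eqref{4.5}.
\qed

\medskip

For $\epsilon\geq0$, let $\varrho$ be the fibred rotation number of the
cocycle, measured as an angle. Where $L>0$ we have
$\varrho\equiv\pi k\theta\pmod\pi$ for a locally constant integer $k$,
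which we call the label. On the lines $\epsilon=0$ it is the usual gap
label. Let $h_k(\epsilon)$ be the maximum of $L$ over the points with
given $\epsilon$ and label $k$, or zero if there are none. The conjugacy
in \eqref{4.3} is the product of $R_{\pi x}$ and a constant matrix of
negative determinant. It replaces $\varrho$ by $\pi\theta-\varrho$, so
\begin{equation}\label{4.7}
h_k(\epsilon)=h_{1-k}(1/\epsilon).
\end{equation}

\begin{lem}\label{L4.3}
Let $K\geq1$ and $\epsilon>0$. Then $h_k(\epsilon)\geq h_K$ for
$1-K\leq k\leq K$, and $h_k(\epsilon)\leq h_K$ for all other $k$.
\end{lem}

{\sl Proof.}
Points with $0\leq\epsilon\leq1$ and large $|\Delta|$ have label $0$,
because of the invariant constant cone. For $k\neq0$ the function
$h_k(\epsilon)$ is therefore continuous on $[0,\infty)$, with
$h_k(0)=h_k$. Define
\begin{equation*}
h\Big(k-\frac{\epsilon}{1+\epsilon}\Big)=h_k(\epsilon)\qquad
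k\geq1,\ \epsilon\geq0 .
\end{equation*}
By \eqref{4.7}, $h_{k+1}(1/\epsilon)=h_{-k}(\epsilon)\to h_k$ as
$\epsilon\to0$. So $h$ is continuous on $(0,\infty)$.

A positive local maximum of $h$ would give a local maximum of $L$ on
$\Su$. This is clear at a nonintegral point. At an integer $k$, take the
point of the line $\varphi=\pi/2$ with label $k$ where $L=h_k$. Near it we
have $L\leq h_k(\epsilon)$ for $\epsilon\geq0$. For $\epsilon<0$ we have
$L\leq h_{-k}(-\epsilon)$, by the symmetry
$(\epsilon,\Delta)\mapsto(-\epsilon,-\Delta)$ in \eqref{4.2}. These two
bounds are the values of $h$ on the two sides of $k$.

By Proposition \ref{P4.2}, $h$ has no positive local maximum. As
$h(k)\to0$, the function $h$ is nonincreasing. The lemma follows from this
and \eqref{4.7}.
\qed

\begin{thm}\label{T4.4}
Let $K$ and $d$ be positive integers.

{\em (i)} If $6K\|d\theta\|_\T\leq1$, then $h_K\geq1/(5d)$.

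{\em (ii)} If $2K\geq q_n$, then $h_K\leq10/q_n$.
\end{thm}

{\sl Proof.}
Fix $\epsilon>0$. Up to a translation of $x$ and conjugation by a constant
rotation, $M_{\epsilon,\varphi}$ equals $R_\varphi M_{\epsilon,0}$. For a
family of this form there is a holomorphic function $w_\epsilon$ on
$\Im\varphi<0$ with the following properties (see \cite[Section 2]{AK}).
The difference $w_\epsilon-i\varphi$ is bounded and $\pi$-periodic,
$\Re w_\epsilon$ is the Lyapunov exponent, and $\Im w_\epsilon$ extends
continuously to the real axis as the nondecreasing function $\varrho$.
Since the exponent is continuous, $w_\epsilon$ has the continuous boundary
values $L+i\varrho$. It is univalent, because $\Im w_\epsilon'>0$. Its
image is the right half-plane with the slits
$(0,h_k(\epsilon)]+i\pi(k\theta+\Z)$ removed.

(i) By Cauchy's theorem,
$\int_0^\pi e^{-2dw_\epsilon(\varphi)}d\varphi=0$. We integrate this
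against $d\epsilon/\epsilon$, multiply by $e^{\pi id\theta}$ and take real
parts. By \eqref{4.5} the integral converges absolutely and the set
$\{L=0\}$ is negligible. With $k=k(\epsilon,\varphi)$ the label, we get
\begin{equation*}
\int_0^\infty\!\!\int_0^\pi e^{-2dL}\cos\big((2k-1)\pi d\theta\big)\,
d\varphi\,\frac{d\epsilon}{\epsilon}=0 .
\end{equation*}
Where $L>h_K$, Lemma \ref{L4.3} gives $|2k-1|<2K$. The cosine then has a
fixed sign and modulus at least $1/2$. Using \eqref{4.5} again, we find
$\frac12e^{-2dh_K}\leq1-e^{-2dh_K}$. Thus $2dh_K\geq\log\frac32>\frac25$.

(ii) Let $u_\epsilon=-\Im w_\epsilon^{-1}$ on the image of $w_\epsilon$,
and $u_\epsilon=0$ elsewhere. This function is continuous, nonnegative and
subharmonic on $\C$. By Green's formula, its Laplacian is the image of
$d\varphi$ under $\varphi\mapsto L+i\varrho$. Therefore
\begin{equation*}
\bar u_\epsilon(t):=\int_0^1u_\epsilon(t+i\pi s)\,ds
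=\frac1\pi\int_0^\pi(t-L)_+\,d\varphi ,
\end{equation*}
and \eqref{4.5} gives
$\int_0^\infty\bar u_\epsilon(t)\,d\epsilon/\epsilon=t^2$.

Put $h=h_K$. By Lemma \ref{L4.3}, $u_\epsilon$ vanishes on the half-lines
$t\leq h$, $s\equiv k\theta$ with $1-K\leq k\leq K$. They cut the region
$t<h$ into half-strips of width at most $2/q_n$ in $s$. In each half-strip
$u_\epsilon$ is dominated by the Poisson integral of its values on $t=h$.
Expanding the Poisson kernel in a sine series, we obtain
\begin{equation*}
\bar u_\epsilon(h/2)\leq2\sum_{m\geq1}e^{-mq_nh/4}\,\bar u_\epsilon(h).
\end{equation*}
Integration in $\epsilon$ gives $e^{q_nh/4}\leq9$, and (ii) follows.
\qed

\section{The density of states and the norm for almost every $\theta$}

We write $\beta_n=\|q_n\theta\|_\T$, and recall that
$(q_{n+1}+q_n)^{-1}<\beta_n<q_{n+1}^{-1}$ and
$\beta_n\leq\beta_{n-1}/a_{n+1}$. For $s\in[0,1]$ and $r>0$ we set
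\begin{equation*}
D_\theta(s,r)=\operatorname{diam}\big\{E\in\Sigma_{\theta,2}\,;\,
|\nu_\theta((E,\infty))-s|\leq r\big\}\leq8 .
\end{equation*}
The set on the right has $\nu_\theta$-measure at least $\min(r,1)$.

Let $a_*$ be a large absolute constant. When $a_{n+1}\geq a_*$, consider
the arcs of $\T$ of length $\beta_n$ that join $k\theta$ to
$(k+q_n)\theta$, for $1\leq k\leq q_n\lfloor a_{n+1}/12\rfloor$. Let
$\GG_n$ be the union of their middle halves. When $a_{n+1}<a_*$, put
$\GG_n=\emptyset$.

\begin{lem}\label{L5.1}
If $a_{n+1}\geq a_*$, and if $s\in\GG_n$ or $s=0$, then
\begin{equation*}
D_\theta(s,\beta_n/5)\leq e^{-a_{n+1}/6}\,D_\theta(s,\beta_n).
\end{equation*}
\end{lem}

{\sl Proof.}
Let $\Gamma\subset(0,1)$ be the open arc that contains $s$, or
$\Gamma=(0,\beta_n)$ if $s=0$. Let $\mathcal J$ be the convex hull of the
points $E$ of the spectrum with $\nu_\theta((E,\infty))\in\Gamma$.

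The labels of the ends of $\Gamma$ are at most $q_{n+1}/6$ in modulus. By
Theorem \ref{T4.4}(i), their slits in the comb \eqref{4.1} have height at
least $1/(5q_n)$. The label $0$ corresponds to an infinite side of the
comb. A label $k'$ with $k'\theta\in\Gamma$ differs from these labels by
at least $q_{n+1}$, so $h_{k'}\leq10/q_{n+1}$ by Theorem \ref{T4.4}(ii).

Hence the comb contains the rectangle $10/q_{n+1}<t<1/(5q_n)$ over
$\Gamma$, and the horizontal sides of this rectangle lie on the boundary.
We take its preimage under $w$ and reflect it in the real axis. The result
is a ring domain that separates $\mathcal J$ from $\infty$ and from the
rest of the spectrum. It is conformally equivalent to an annulus whose
radii have logarithmic ratio
\begin{equation*}
\frac1{\beta_n}\Big(\frac1{5q_n}-\frac{10}{q_{n+1}}\Big)
\geq\frac{a_{n+1}}5-10 .
\end{equation*}
Let $g$ be the distance from $\mathcal J$ to the rest of the spectrum.
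Teichm\"uller's estimate \cite[Chapter 4]{Ah} gives
$e^{a_{n+1}/5-10}\leq16(1+g/|\mathcal J|)$. For large $a_*$ this yields
$|\mathcal J|\leq e^{-a_{n+1}/6}g$. It remains to note that
$D_\theta(s,\beta_n/5)\leq|\mathcal J|$ and $g\leq D_\theta(s,\beta_n)$.
\qed

\medskip

The intervals $[\beta_i/5,\beta_i]$ with $a_{i+1}\geq a_*$ are disjoint,
and $D_\theta(s,r)$ is nondecreasing in $r$. The gains in Lemma \ref{L5.1}
can therefore be multiplied:
\begin{equation}\label{5.1}
D_\theta(s,\beta_n/5)\leq8\exp\Big(-\frac16\sum_{i\leq n,\ s\in\GG_i}
a_{i+1}\Big).
\end{equation}
For $s=0$, the same holds with the sum over all $i\leq n$ such that
$a_{i+1}\geq a_*$.

By L\'evy's theorem, $n^{-1}\log q_n$ has a finite positive limit for
almost every $\theta$. The first partial quotient is not integrable, so
the ergodic theorem for the Gauss map gives, for almost every $\theta$,
\begin{equation}\label{5.2}
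\lim_{T\to\infty}\ \lim_{n\to\infty}\ \frac1n
\sum_{i\leq n,\ a_{i+1}\geq a_*}\min(a_{i+1},T)=\infty .
\end{equation}

\begin{thm}\label{T5.2}
For almost every $\theta$, the measure $\nu_\theta$ is carried by a set of
packing dimension zero. For almost every $\phi$, the same set carries all
the spectral measures of $H(\theta,2,\phi)$.
\end{thm}

{\sl Proof.}
Fix $\theta$ with the two properties above, and let $a_{n+1}\geq a_*$. The
arcs defining $\GG_n$ have disjoint interiors, so
\begin{equation*}
|\GG_n|=\tfrac12\,q_n\beta_n\lfloor a_{n+1}/12\rfloor\geq1/60 .
\end{equation*}
The arc starting at $k\theta$ lies within $1/(6q_n)$ of $kp_n/q_n$. Each
interval of length $1/q_n$ centred at a multiple of $1/q_n$ therefore
contains exactly $\lfloor a_{n+1}/12\rfloor$ arcs. Hence, for any interval
$\Gamma$, the numbers $|\GG_n\cap\Gamma|$ and $|\GG_n|\,|\Gamma|$ differ by
at most $2/q_n$. Since $\GG_m$ has at most $q_{m+1}$ components, we get
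for $m<n$
\begin{equation*}
\big|\,|\GG_m\cap\GG_n|-|\GG_m|\,|\GG_n|\,\big|
\leq2q_{m+1}/q_n\leq C\,2^{-(n-m)/2}.
\end{equation*}

For each $T$, the strong law of large numbers thus applies to the bounded
functions $\min(a_{i+1},T)(1_{\GG_i}-|\GG_i|)$ of $s$. In view of
\eqref{5.2}, the sum in \eqref{5.1} divided by $n$ tends to infinity for
almost every $s$. By L\'evy's theorem, such $s$ satisfy
$D_\theta(s,r)=O(r^A)$ as $r\to0$, for every $A$.

The map $E\mapsto\nu_\theta((E,\infty))$ sends $\nu_\theta$ to Lebesgue
measure. So for $\nu_\theta$-almost every $E$ and every $A$, we have
$\nu_\theta([E-r^A,E+r^A])\geq r$ when $r$ is small. The upper local
dimension of $\nu_\theta$ is zero at these points, and they form a set of
packing dimension zero. The last assertion holds because $\nu_\theta$ is
the average over $\phi$ of the spectral measure of any fixed basis vector
of $\ell^2(\Z)$.
\qed

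\begin{thm}\label{T5.3}
For almost every $\theta$, the norm of the Harper operator has the
expansion \eqref{I6}.
\end{thm}

{\sl Proof.}
Let $\theta$ be as before, and assume also that
$\|k\theta\|_\T\geq c\,k^{-3/2}$ for all $k\geq1$. For large $j$ put
$K=2^j$, $N=K^4$ and $r_j=N^{-6}$. Let $F_j(\theta')$ be the largest
eigenvalue of the compression of $H(\theta',2,0)$ to the sites
$1,\dots,N$. We claim that for every $A$,
\begin{equation}\label{5.3}
0\leq\|H_{\theta'}\|-F_j(\theta')\leq C_A\,r_j^A\qquad
|\theta'-\theta|\leq r_j .
\end{equation}

By continuity we may take $\theta'$ irrational. It has the same
convergents as $\theta$ up to denominator $K$. We apply \eqref{5.1} to
$\theta'$, with $s=0$ and with the largest $n$ such that
$q_{n+1}\leq K/30$. By \eqref{5.2}, $D_{\theta'}(0,3/K)=O(K^{-A})$ for
every $A$. Hence there is $E\geq\|H_{\theta'}\|-C_Ar_j^A$ with
$\nu_{\theta'}((E,\infty))\geq3/K$.

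Count the eigenvalues above $E$ of the compression of $H(\theta',2,\phi)$
to the sites $1,\dots,K$. Cutting a bond is a perturbation of rank two, so
the average of this number over $\phi$ is at least
$K\nu_{\theta'}((E,\infty))-2\geq1$. The number is therefore positive on a
set of phases of measure at least $1/K$. The boundary points of this set
are zeros of a trigonometric polynomial of degree $K$, so the set contains
an interval of length $1/(2K^2)$. The points $k\theta'$,
$0\leq k\leq N-K$, are $CN^{-2/3}$-dense in $\T$, and one of them falls in
that interval. The variational principle gives $F_j(\theta')>E$, which
proves \eqref{5.3}.

The matrix that defines $F_j$ has simple eigenvalues for real $\theta'$.
Its discriminant is a nonzero trigonometric polynomial in $\theta'$ of
degree at most $N^3$. By the Borel--Cantelli lemma, for almost every
$\theta$ and all large $j$ it has no zero in the complex disc
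$|\theta'-\theta|<r_j$. Then $F_j$ extends holomorphically to this disc,
where $|F_j|\leq5$.

By \eqref{5.3} and the two-constants theorem, $F_{j+1}-F_j=O(r_j^A)$ on
the disc of radius $r_{j+1}/2$, for every $A$. Cauchy's estimates show
that the $k$-th Taylor coefficient of $F_j$ at $\theta$ is
$b_k+O(r_j^A)$, for some $b_k$ and every $A$. Given a small $\delta$,
choose $j$ with $r_{j+1}^2<|\delta|\leq r_j^2$. The Taylor remainder of
order $m$ of $F_j$ at $\theta+\delta$ is then $O(|\delta|^{(m+1)/2})$.
Taking $m=2n+1$ and using \eqref{5.3}, we obtain \eqref{I6}.
\qed

\end{document}
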